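\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\CH}{CH}
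\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\et}{\mathrm{et}}

\begin{document}

\title{Chow motives and inseparable field extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Rost nilpotence principle predicts that a correspondence which vanishes after a field extension is nilpotent. Gille proved it for surfaces in characteristic zero by Galois descent, a method which does not reach inseparable extensions. We prove the principle, with integer coefficients and a uniform exponent, for all smooth projective surfaces and all birationally ruled threefolds over an arbitrary field. The main step, valid in every dimension, is that such correspondences act nilpotently on cycles of codimension two. We then show that some restriction on the dimension is needed, even for purely inseparable extensions. For every prime $p$ we construct a nonzero Chow motive, over a field $k$ of characteristic $p$, which vanishes over $k^{1/p}$.
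\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Rost nilpotence}
Let $X$ be a smooth projective scheme over a field $k$, and $M(X)$ its Chow motive with integer coefficients. One says that {\em Rost nilpotence} holds for $X$ if, for every field extension $K/k$, the kernel of
\begin{equation}\label{eq:basechange}
\End(M(X)) \longrightarrow \End(M(X_K))
\end{equation}
consists of nilpotent elements. This property is what allows one to descend motivic decompositions from $K$ to $k$. Rost \cite{Rost} proved it for quadrics, and Chernousov-Gille-Merkurjev \cite{CGM} for projective homogeneous varieties. Gille proved it for geometrically rational surfaces \cite{Gille1} and, in characteristic zero, for all surfaces \cite{Gille2}. Rosenschon-Sawant \cite{RS} established an analogue for \'etale motivic cohomology over perfect fields. They deduced, in characteristic zero, a second proof for surfaces and the case of birationally ruled threefolds. Explicit exponents, and a recent account of what is known, can be found in Kumallagov's article \cite{Kumallagov}.

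\subsection*{Inseparable extensions}
The proofs for surfaces rest on Galois descent. As noted in the introduction of \cite{Diaz}, the method of \cite{RS} applies to surfaces over perfect fields of characteristic $p$. Over an imperfect field, however, a correspondence which vanishes over $\overline{k}$ has no reason to vanish over a Galois extension. A purely inseparable extension does not change Chow groups once $p$ is inverted, so the difficulty lies entirely in the $p$-primary torsion. Rost nilpotence for cycles of this kind is singled out as a problem by Sandeep-Sawant \cite{SS}.

\subsection*{Motivation}
This leaves three questions:
\begin{itemize}
\item[{\bf Q1:}] {\it What replaces Galois descent for an inseparable extension?}
\item[{\bf Q2:}] {\it Does Rost nilpotence hold for surfaces over an arbitrary field, without inverting the characteristic?}
\item[{\bf Q3:}] {\it Can a purely inseparable extension annihilate a nonzero Chow motive?}
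\end{itemize}
We answer them in \S\ref{sec:statements}. Explicit examples are described in \S\ref{sec:examples}.

\section{Statement of results}\label{sec:statements}
Let $k$ be an arbitrary field. Write $I(X)$ for the kernel of \eqref{eq:basechange} when $K=\overline{k}$. Extensions of algebraically closed fields induce injections on Chow groups, with any coefficients. Hence $I(X)$ contains the kernel of \eqref{eq:basechange} for every $K$.

We answer Q1 by using the flat descent filtration on algebraic $K$-theory. It yields the following result.

\begin{theorem}\label{thm:codim2}
Let $X$ be a smooth projective $k$-scheme of pure dimension $d$. For every field extension $F/k$, the ideal $I(X)^{5(d+1)}$ annihilates $\CH^2(X_F)$.
\end{theorem}

From it we deduce a positive answer to Q2.

\begin{theorem}\label{thm:surfaces}
Let $X$ be a smooth projective $k$-scheme.
\begin{itemize}
\item[(i)] If $\dim X\leq 2$, then $I(X)^{17}=0$.
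\item[(ii)] If $X$ is a threefold birational to $S\times\bbP^1$, with $S$ a smooth projective surface, then $I(X)^{37}=0$.
\end{itemize}
In both cases Rost nilpotence holds for $X$ with coefficients in $\bbZ$, and with coefficients in $\bbF_q$ for every prime $q$.
\end{theorem}

In particular, no field extension annihilates a nonzero summand of the motive of a surface. In higher dimension the answer to Q3 is nevertheless positive.

\begin{theorem}\label{thm:insep}
Let $p$ be a prime, $k_0$ an algebraic closure of $\bbF_p(s)$, and $k=k_0(b)$ a rational function field. There is a nonzero Chow motive $M$ over $k$, with integer coefficients, such that $M_{k^{1/p}}=0$. The reduction of $M$ modulo $p$ is also nonzero.
\end{theorem}

Here $k^{1/p}=k(b^{1/p})$ has degree $p$ over $k$. Since the inclusion $k\subset k^{1/p}$ is isomorphic to the Frobenius endomorphism of $k$, we obtain:

\begin{corollary}
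Over this field $k$, neither the Frobenius twist nor the passage to the perfect closure is conservative on Chow motives with coefficients in $\bbZ$ or in $\bbF_p$. In particular, Rost nilpotence fails for a purely inseparable extension of degree $p$.
\end{corollary}

\begin{remark}[Earlier ideas]
The plan of the proof of Theorem \ref{thm:surfaces} is that of \cite{Gille2,RS}: a finite descent filtration in weight two, followed by Rost's lemma. The flat descent that we need at $p$ comes from Bhatt-Morrow-Scholze \cite{BMS}.

The proof of Theorem \ref{thm:insep} shows that nilpotence would bound the Hodge numbers of every smooth specialization of the fixed locus of a $\mu_p$-action, and then violates that bound. Passing from a vanishing statement to a numerical inequality through modular representations of symmetric groups is an idea used in topology by Kuhn-Lloyd \cite{KL}, following J.~Smith. The bound rests on an integral form of Kimura's finite-dimensionality for curves \cite{Kimura}. It is violated by the differential forms on inseparable covers that appear in the work of Koll\'ar \cite{Kollar} and Totaro \cite{Totaro}.
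\end{remark}

\section{Examples}\label{sec:examples}
The motive of Theorem \ref{thm:insep} is a summand of a power of an explicit Severi-Brauer scheme over a product of two curves. Let $k_0$ and $k$ be as in that theorem, and put $l:=k(b^{1/p})$.

\subsection*{Cyclic Severi-Brauer schemes}
Let $\bbZ/p$ act on $\bbP^{p-1}$ by cyclic permutation of the coordinates, and let $\mu_p$ act by $\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1})$. These two actions commute. Given a $\bbZ/p$-torsor $Y\to B$ of smooth projective $k_0$-schemes, set
\begin{equation}\label{eq:twist}
P:=(Y\times\bbP^{p-1})/(\bbZ/p)\,,\qquad X:=(P\times_{k_0}\Spec l)/\mu_p\,,
\end{equation}
where $\Spec l$ is viewed as a $\mu_p$-torsor over $k$. The scheme $P$ is the projectivization of a vector bundle of rank $p$ on $B$. The $k$-scheme $X$ is smooth and projective, and $X_l\simeq P_l$.

\subsection*{The covers}
Choose $m_1$, $m_2$ and $c$ according to the following table:
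\[
\begin{array}{c|c|c|c}
 & p=2 & p=3 & p\geq 5\\ \hline
(m_1,m_2) & (3,3) & (2,4) & (2,2)\\
c & 2/9 & 3/8 & (p-4)/4
\end{array}
\]
Let $n$ be a positive common multiple of $m_1$ and $m_2$, and put $g_i:=1+n(m_i-1)/2$. We take $n$ so large that
\begin{equation}\label{eq:large}
c\,n^2>p^2(g_1+g_2)\,.
\end{equation}

Let $R$ be the henselization of $\overline{\bbF}_p[s]$ at $(s)$, so that $k_0$ is an algebraic closure of its fraction field. Choose an elliptic curve $\cE/R$ with ordinary generic fiber and supersingular special fiber. Let $D\subset\cE$ be the union of $n$ disjoint sections. Since $m_i$ divides $n$ and is prime to $p$, there is a line bundle $\cL_i$ with $\cL_i^{\otimes m_i}\simeq\cO(D)$. It defines a cyclic cover $\cC_i\to\cE$ of degree $m_i$, totally ramified along $D$. The curve $\cC_i$ is smooth over $R$, of genus $g_i$.

Let $\sigma:\cB:=\cC_1\times_R\cC_2\to\cE$ be the sum of the two covering maps, and let $V:\cE^{(p)}\to\cE$ be the Verschiebung. Set
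\begin{equation}\label{eq:Y}
\cY:=\cB\times_{\sigma,\cE,V}\cE^{(p)}\,.
\end{equation}
Denote by $C_i$, $B$ and $Y$ the fibers over $k_0$. Over $k_0$ the isogeny $V$ is \'etale of degree $p$, so $Y\to B$ is a $\bbZ/p$-torsor. Let $X$ be the associated $k$-scheme \eqref{eq:twist}. Finally, put
\begin{equation}\label{eq:numbers}
e:=(2g_1-2)(2g_2-2)\,,\qquad r:=pe+4p^2(g_1+g_2)+1\,,\qquad N:=\frac{r(r+1)}{2}\,.
\end{equation}
We show in \S\ref{sec:final} that $M(X^N)$ has a summand $M$ as in Theorem \ref{thm:insep}.

\begin{example}[Characteristic two]
For $p=2$ we may take $n=39$. Then $X$ is a smooth conic bundle over a product of two curves of genus $40$, and $r=13449$.
\end{example}

\begin{remark}[Dimension]
The dimension of $X^N$ is very large. By Theorem \ref{thm:surfaces}, no example exists in dimension at most two. We do not determine the smallest dimension in which a purely inseparable extension can annihilate a motive.
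\end{remark}

\subsection*{Notations}
We write $F^iK_0$ for the filtration by codimension of support, and $\fS_N$ for the symmetric group. The group ring $\bbZ[\fS_N]$ acts on the $N$-th tensor power of any motive. On $M(X)^{\otimes N}=M(X^N)$ it acts through the graphs of the permutations of the factors.

\section{Preliminaries on correspondences}
The first lemma is due to Rost; see \cite{Brosnan}, and \cite{Kumallagov} for the form used here.

\begin{lemma}\label{lem:Rost}
Let $X$ be smooth projective of pure dimension $d$, and let $\alpha_0,\ldots,\alpha_d\in\End(M(X))$. If $\alpha_i$ annihilates $\CH_i(X_F)$ for every $i$ and every field extension $F/k$, then $\alpha_d\circ\cdots\circ\alpha_0=0$.
\end{lemma}
\begin{proof}
Let $G_j\subset\CH_d(X\times X)$ consist of the classes supported on $T\times X$ for some closed $T\subset X$ of dimension at most $j$. At a generic point $x$ of $T$ of dimension $j$, such a cycle restricts to an element of $\CH_{d-j}(X_{k(x)})$. The action of a correspondence on $\CH_*(T\times X)$ commutes with this restriction. The localization sequence therefore gives $\alpha_{d-j}\circ G_j\subset G_{j-1}$. The diagonal lies in $G_d$, and $G_{-1}=0$.
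\end{proof}

The second lemma compares integer and finite coefficients.

\begin{lemma}\label{lem:transfer}
Let $l/k$ be a finite normal extension and $q$ a prime. Write $[l:k]=q^au$ with $u$ prime to $q$. If $f\in\End(M(X))$ and $f_l$ is divisible by $q$, then there is an $h\in\End(M(X))$ with $h_l=0$ and $h\equiv uf^{a+1}$ modulo $q$.
\end{lemma}
\begin{proof}
Write $f_l=qg$, and let $\mathrm{tr}$ denote push-forward of cycles from $l$ to $k$. For every cycle class $z$ over $l$, we have $\mathrm{tr}(z)_l=[l:k]_{\mathrm{insep}}\sum_\tau\tau z$, where $\tau$ runs over $\mathrm{Aut}(l/k)$. Since $q\,\tau g=qg$, the class $qg^{a+1}$ is fixed by every $\tau$. Hence
\[
q\,\mathrm{tr}(g^{a+1})_l=q\,[l:k]\,g^{a+1}=uf_l^{a+1}\,.
\]
Take $h:=uf^{a+1}-q\,\mathrm{tr}(g^{a+1})$.
\end{proof}

\section{Flat descent in weight two}\label{sec:descent}
Fix a field $k$ and a prime power $m$. Call a $k$-scheme {\em admissible} if it is a separated local complete intersection of finite type over some field extension of $k$. Let $K(T)$ be the connective $K$-theory spectrum of perfect complexes on $T$, so that $K_j(T;\bbZ/m)=\pi_j(K(T)/m)$. The following proposition collects the known results that we need.

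\begin{proposition}\label{prop:T}
There are a presheaf of spectra $\cT$ on admissible schemes and a map $K/m\to\cT$ with the following properties.
\begin{itemize}
\item[(i)] We have $\pi_j\cT(T)=0$ for every $T$ and every $j>4$.
\item[(ii)] The presheaf $\cT$ satisfies Zariski descent. It also satisfies descent along $T\otimes_kl\to T$ for every finite field extension $l/k$.
\item[(iii)] On a scheme which is smooth over a field, the induced map of Zariski homotopy sheaves is injective in degree $1$ and bijective in degree $2$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $O$ denote a local ring of a scheme as in (iii).

Assume first that $m$ is invertible in $k$. By the theorems of Gabber and Suslin \cite{Gabber,Suslin}, the \'etale homotopy sheaves of $K/m$ are $\mu_m^{\otimes i}$ in degree $2i\geq0$, and zero otherwise. Let $\cT$ be the \'etale hypercohomology of the Postnikov truncation $\tau_{\leq4}$ of this sheaf of spectra. It is an iterated extension of the presheaves $R\Gamma_\et(-,\mu_m^{\otimes i})[2i]$ for $i=0,1,2$. This gives (i). It also gives (ii), because the \'etale and flat cohomology of $\mu_m^{\otimes i}$ agree.

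In degree $1$, the composition $K_1(O;\bbZ/m)\to\pi_1\cT(O)\to H^1_\et(O,\mu_m)$ is the Kummer isomorphism. In degree $2$, the first of the exact sequences
\begin{gather*}
0\to K_2(O)/m\to K_2(O;\bbZ/m)\to\mu_m(O)\to0\,,\\
0\to H^2_\et(O,\mu_m^{\otimes2})\to\pi_2\cT(O)\to\mu_m(O)
\end{gather*}
maps to the second. The map on the left is, up to sign, the norm residue homomorphism. It is bijective by the Merkurjev-Suslin theorem \cite{MS} and the Gersten resolutions \cite{Quillen,BO}. This proves (iii).

Assume now that $m=p^\nu$ with $p=\mathrm{char}(k)$. Admissible schemes are quasisyntomic, and $T\otimes_kl\to T$ is a quasisyntomic cover. By \cite[Thm.~1.12]{BMS}, topological cyclic homology has a complete filtration by quasisyntomic sheaves, with graded pieces $\bbZ_p(i)[2i]$ for $i\geq0$. Set $\cT:=(\mathrm{TC}/\Fil^3)/m$, with the map induced by the cyclotomic trace. Then (ii) holds. On quasiregular semiperfect rings, which form a basis of the topology, $\bbZ_p(i)$ is a complex of $p$-torsion-free groups in cohomological degrees $0$ and $1$; see \cite[\S8]{BMS}. Hence $\bbZ_p(i)/m$ has no cohomology in negative degrees, which gives (i).

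On schemes smooth over a field we have $\bbZ_p(i)/m\simeq R\Gamma_\et(-,W_\nu\Omega^i_{\log})[-i]$. This is \cite[Thm.~1.15]{BMS} over $\bbF_p$, and the general case follows by passing to filtered colimits \cite[\S5]{AMMN}. On such schemes $\cT$ is therefore the \'etale Postnikov truncation $\tau_{\leq2}$ of $\mathrm{TC}/m$. The trace is an isomorphism on \'etale homotopy sheaves, by Geisser-Hesselholt \cite{GH}. Moreover $K_j(O;\bbZ/m)=H^0_\et(O,W_\nu\Omega^j_{\log})$, by Geisser-Levine \cite{GL}. Thus $K_j(O;\bbZ/m)\to\pi_j\cT(O)$ is split injective for $j=1$ and bijective for $j=2$.
\end{proof}

Let $\partial:K_1(T;\bbZ/m)\to K_0(T)$ be the boundary map. Its image is the $m$-torsion subgroup.

\begin{lemma}\label{lem:detect}
Let $T$ be admissible and smooth over a field. If $y\in K_1(T;\bbZ/m)$ maps to zero in $\pi_1\cT(T)$, then $\partial y\in F^3K_0(T)$.
\end{lemma}
\begin{proof}
For $\cF=K/m$ and $\cF=\cT$, consider the descent spectral sequence
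\[
H^a_{\mathrm{Zar}}(T,\pi_j\cF)\Longrightarrow\pi_{j-a}\cF(T)\,.
\]
No differential arrives in the columns $a=0$ and $a=1$. So the first two graded pieces of $\pi_1\cF(T)$ embed in $H^0(T,\pi_1\cF)$ and $H^1(T,\pi_2\cF)$. By Proposition \ref{prop:T}(iii), the class $y$ has filtration $a\geq2$.

Now pass to the colimit over the open subsets $U\subset T$ whose complement has codimension at least $2$. Their intersection is a noetherian space of dimension at most $1$. Hence the columns $a\geq2$ vanish in the colimit, and $y$ vanishes on one such $U$.

By localization, $y$ comes from $G_1(T\setminus U;\bbZ/m)$. So $\partial y$ is the push-forward of a torsion element of $G_0(T\setminus U)$. A torsion element has length zero at every generic point of $T\setminus U$. It is therefore supported in codimension at least $3$ in $T$.
\end{proof}

For $X$ smooth projective over $k$, the group $K_0(X\times X)$ is a ring under composition of Fourier-Mukai kernels. It acts on $K_*(X_A)$ and on $K_*(X_A;\bbZ/m)$ for every $k$-algebra $A$.

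\begin{proposition}\label{prop:five}
Let $l/k$ be a finite field extension, and let $\psi_1,\ldots,\psi_5$ be elements of $K_0(X\times X)$ which vanish over $l$. Then, for every field extension $F/k$,
\[
\psi_5\cdots\psi_1\,K_0(X_F)\subset F^3K_0(X_F)\,.
\]
\end{proposition}
\begin{proof}
Put $T:=X_F$, and let $T_j:=T\otimes_kl^{\otimes(j+1)}$, for $j\geq0$, be the \v{C}ech nerve of $T\otimes_kl\to T$. These schemes are admissible, although in general not reduced.

An element of $\psi_1K_0(T)$ vanishes on $T_0$, so it is killed by $[l:k]$. Treating its primary components separately, we may write it as $\partial y$ with $y\in K_1(T;\bbZ/m)$ and $m$ a prime power. By Lemma \ref{lem:detect}, it suffices to show that $\psi_5\cdots\psi_2\,y$ maps to zero in $\pi_1\cT(T)$.

For $\cF=K/m$ and $\cF=\cT$, set $\Tot_{-1}:=0$ and
\[
D^j\cF:=\ker\big(\pi_1\cF(T)\to\pi_1\Tot_{j-1}\cF(T_\bullet)\big)\,.
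\]
The fiber of $\Tot_j\to\Tot_{j-1}$ is $\Sigma^{-j}\mathrm{N}^j$, where $\pi_*\mathrm{N}^j$ is naturally a subgroup of $\pi_*\cF(T_j)$.

Represent $\psi_i$ by a perfect complex on $X\times X$. The associated Fourier-Mukai functor gives an endomorphism of the functor $A\mapsto K(X_A)/m$, and hence of the whole tower. It acts as zero on $K_*(T_j;\bbZ/m)$ for every $j\geq0$, because $T_j=X_A$ for an $l$-algebra $A$. The image in $\pi_1\Tot_j$ of an element of $D^j(K/m)$ comes from $\pi_{j+1}\mathrm{N}^j$, and so it is killed by $\psi_i$. Therefore
\[
\psi_i\,D^j(K/m)\subset D^{j+1}(K/m)\,.
\]
It follows that $\psi_5\cdots\psi_2\,y$ lies in $D^4(K/m)$, and its image lies in $D^4\cT$.

It remains to see that $D^4\cT=0$. By Proposition \ref{prop:T}(ii), we have $\cT(T)=\Tot\cT(T_\bullet)$. By Proposition \ref{prop:T}(i), the spectra $\Sigma^{-j}\mathrm{N}^j$ attached to $\cT$ have no homotopy in positive degrees when $j\geq4$. The same then holds for the fiber of $\Tot\to\Tot_3$. Hence $\pi_1\Tot\to\pi_1\Tot_3$ is injective.
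\end{proof}

\section{Proof of Theorems \ref{thm:codim2} and \ref{thm:surfaces}}
We use the following facts about smooth projective schemes; see \cite[Examples 15.1.5 and 15.3.6]{Fulton}. The filtration $F^\bullet K_0$ is multiplicative. The natural surjections $\CH^i\to F^iK_0/F^{i+1}K_0$ are compatible with products, flat pull-backs and proper push-forwards, and they are bijective for $i\leq2$. In particular, if $X$ has pure dimension $d$, then $F^i\circ F^j\subset F^{i+j-d}$ in $K_0(X\times X)$.

Take $5(d+1)$ elements $f_i\in I(X)$, and a finite extension $l/k$ over which they all vanish. Lift $f_i$ to $\varphi_i\in F^dK_0(X\times X)$. Over $l$, each $\varphi_i$ lies in $F^{d+1}$. So, over $l$, a product of $d+1$ of them lies in $F^{2d+1}=0$. By Proposition \ref{prop:five}, the product of all the $\varphi_i$ sends $K_0(X_F)$ into $F^3K_0(X_F)$. Now $\varphi_i$ acts as $f_i$ on
\[
F^2K_0(X_F)/F^3K_0(X_F)=\CH^2(X_F)\,.
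\]
This proves Theorem \ref{thm:codim2}.

\subsection*{Proof of Theorem \ref{thm:surfaces}}
Since $X$ is smooth and proper, $\CH^0(X_F)$ and $\CH^1(X_F)$ inject into the corresponding groups over $\overline{F}$. So they are annihilated by $I(X)$.

For (i) we may assume that $X$ has pure dimension $2$, because $M(X')$ is a summand of $M(X'\times\bbP^j)$ for each component $X'$. By Theorem \ref{thm:codim2}, the ideal $I(X)^{15}$ annihilates $\CH_0(X_F)$. Lemma \ref{lem:Rost} gives the exponent $15+1+1=17$.

For (ii), the closure of the graph of a birational map induces an isomorphism on $\CH_0$ over every field extension, with inverse given by its transpose; see \cite[Example 16.1.11]{Fulton}. Hence there are morphisms $\alpha:M(X)\to M(S)$ and $\beta:M(S)\to M(X)$ such that $\beta\alpha$ acts as the identity on every $\CH_0(X_F)$. For $f_1,\ldots,f_{15}\in I(X)$, the product $f_{15}\cdots f_1$ acts on this group as
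\[
\beta(\alpha f_{15}\beta)\cdots(\alpha f_1\beta)\alpha\,.
\]
This action is zero, since $\alpha f_i\beta\in I(S)$. By Theorem \ref{thm:codim2}, the ideal $I(X)^{20}$ annihilates $\CH_1(X_F)$. Lemma \ref{lem:Rost} gives the exponent $15+20+1+1=37$.

Finally, a correspondence with coefficients in $\bbF_q$ which vanishes over some extension vanishes over a finite normal one. It is then nilpotent, by Lemma \ref{lem:transfer} and the integral statement. \qed

\section{Antisymmetrizers}\label{sec:anti}
In this section motives have coefficients in $\bbF_p$. Let $a_j:=\sum_{\tau\in\fS_j}\mathrm{sgn}(\tau)\tau$. For a motive $M$, let $\rho(M)$ be the least $j\geq0$ such that $a_{j+1}$ acts as zero on $M^{\otimes(j+1)}$, or $\infty$ if there is none. This number is unchanged by Tate twists, and it equals $1$ for a Tate motive of rank one. Moreover,
\begin{equation}\label{eq:subadd}
\rho(M\oplus M')\leq\rho(M)+\rho(M')\,.
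\end{equation}
Indeed, if $j>\rho(M)+\rho(M')$, then each term of the expansion of $(M\oplus M')^{\otimes j}$ has more than $\rho(M)$ factors $M$ or more than $\rho(M')$ factors $M'$. The element $a_j$ is a left multiple of the antisymmetrizer of those factors.

Let $C$ be a smooth projective geometrically connected curve of genus $g\geq1$ with a rational point $o$. Let $h^1(C)$ be the summand of $M(C)$ cut out by the projector $\Delta-[o\times C]-[C\times o]$. With rational coefficients, the next lemma is due to Kimura \cite{Kimura}.

\begin{lemma}\label{lem:Kimura}
The element $\sum_{\tau\in\fS_{2g+1}}\tau$ acts as zero on $h^1(C)^{\otimes(2g+1)}$.
\end{lemma}
\begin{proof}
Put $j:=2g+1$, and let $\pi:C^j\to C^{(j)}$ be the map to the symmetric power. It is finite, flat and generically Galois. So $\pi^*\pi_*=\sum_\tau\tau$ as correspondences.

The variety $C^{(j)}$ is the projectivization of a vector bundle of rank $g+2$ on the Jacobian $J$; see \cite{Mattuck}. Its hyperplane class $\xi$ is the locus of divisors containing $o$. Thus $\pi^*\xi=\sum_io_i$, where $o_i$ is the pull-back of $[o]$ from the $i$-th factor. Chern classes on $J$ vanish in degrees above $g$, so $\xi^{g+2}$ is a $\CH^*(J)$-linear combination of $\xi^2,\ldots,\xi^{g+1}$.

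Let $\varepsilon$ be the projector of $h^1(C)^{\otimes j}$, and let $T$ be smooth projective. The formula for the projector gives $o_i\cdot\varepsilon z=0$ and $\varepsilon(o_i\cdot z)=0$ for every cycle class $z$ on $T\times C^j$. Write
\[
w:=\pi_*\varepsilon z=\sum_{i=0}^{g+1}w_i\xi^i\,,
\]
where the $w_i$ are classes on $T\times J$. By the projection formula, $\xi w=0$. The coefficient of $\xi$ in $\xi w$ is $w_0$. Hence $w_0=0$, and $w=\xi w'$ for some $w'$. It follows that
\[
\varepsilon\pi^*\pi_*\varepsilon z=\sum_i\varepsilon(o_i\cdot\pi^*w')=0\,.
\]
Since $\varepsilon$ commutes with $\fS_j$, Manin's identity principle concludes the proof.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $C_1$ and $C_2$ be curves as above, of genera $g_1$ and $g_2$. Let $P$ be the projectivization of a vector bundle of rank $p$ on $C_1\times C_2$. Then
\[
\rho(M(P))\leq p(2g_1-2)(2g_2-2)+4p^2(g_1+g_2)\,.
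\]
\end{proposition}
\begin{proof}
Let $U$ be a vector space of dimension $u<j$ over a field. By De Concini-Procesi \cite[\S4]{DP}, the kernel of the action of the group algebra of $\fS_j$ on $U^{\otimes j}$ is the two-sided ideal generated by $a_{u+1}$.

Put $U_i:=\bbF_p^{2g_i}$, and let $A_i\subset\End(U_i^{\otimes j})$ be the image of $\bbF_p[\fS_j]$ under the permutation action twisted by the sign. By the preceding result and Lemma \ref{lem:Kimura}, the action of $\bbF_p[\fS_j]$ on $h^1(C_i)^{\otimes j}$ factors through $A_i$.

The image of $a_j$ in $A_i$ is the symmetrizer of $U_i^{\otimes j}$. It vanishes if $j>2g_i(p-1)$, since every basis tensor then contains some basis vector at least $p$ times. Hence $\rho(h^1(C_i))\leq2g_i(p-1)$.

The action on $(h^1(C_1)\otimes h^1(C_2))^{\otimes j}$ factors through
\[
A_1\otimes A_2\subset\End\big((U_1\otimes U_2)^{\otimes j}\big)\,.
\]
Here the two signs cancel, so $a_j$ maps to the antisymmetrizer. This vanishes if $j>4g_1g_2$. Hence $\rho(h^1(C_1)\otimes h^1(C_2))\leq4g_1g_2$.

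Up to twists, $M(C_1\times C_2)$ is the sum of four Tate motives, two copies of each $h^1(C_i)$, and $h^1(C_1)\otimes h^1(C_2)$. By \eqref{eq:subadd},
\[
\rho(M(C_1\times C_2))\leq4+4(p-1)(g_1+g_2)+4g_1g_2=(2g_1-2)(2g_2-2)+4p(g_1+g_2)\,.
\]
Finally, $M(P)$ is the sum of $p$ twists of $M(C_1\times C_2)$.
\end{proof}

Since $a_r^2=r!\,a_r$, the antisymmetrizer itself is nilpotent modulo $p$ when $r\geq p$. We therefore need another element of the ideal that it generates.

\begin{lemma}\label{lem:staircase}
Let $r\geq1$ and $N=r(r+1)/2$. The two-sided ideal of $\bbZ[\fS_N]$ generated by $a_r$ contains an element $f$ with the following property. If $W$ is a finite-dimensional $\bbZ/2$-graded vector space of total dimension at least $r$, over any field, then $f$ does not act nilpotently on $W^{\otimes N}$. Here $\fS_N$ acts with the Koszul signs.
\end{lemma}
\begin{proof}
Let $t$ be a tableau of shape $\lambda=(r,r-1,\ldots,1)$. Let $\kappa_t$ be its column antisymmetrizer, and $e_t$ the associated polytabloid in the Specht module $S^\lambda$. Let $w$ be the permutation which reverses every row of $t$. Set $f:=\kappa_tw$. The first column has length $r$, so $f$ lies in the required ideal.

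For the standard bilinear form on tabloids, $\kappa_tv=\langle v,e_t\rangle e_t$ for every $v$. As the rows of $\lambda$ have distinct lengths, the tabloid of $t$ is the only one which occurs in both $e_t$ and $e_{wt}$. So $\langle e_{wt},e_t\rangle=1$; see \cite[\S4 and the proof of Lemma 10.4]{James}. Therefore $fe_t=e_t$.

Let $(a|a')$ be the graded dimension of $W$. By Berele-Regev \cite[Thm.~3.20]{BR}, the representation $S^\lambda_\bbQ$ occurs in $(\bbQ^{a|a'})^{\otimes N}$ if and only if $\lambda_{a+1}\leq a'$. This holds because $a+a'\geq r$. So $1$ is a root of the characteristic polynomial of $f$ on $(\bbZ^{a|a'})^{\otimes N}$, and it remains a root over every field.
\end{proof}

\section{Fixed points of $\mu_p$}
Let $Y\to B$ be a $\bbZ/p$-torsor of smooth projective $k_0$-schemes, and let $P$ and $X$ be as in \eqref{eq:twist}. Let $v_0\in\bbP^{p-1}$ be the first coordinate point. The map $y\mapsto(y,v_0)$ identifies $Y$ with the fixed locus of $\mu_p$ on $P$. Its normal bundle is $\cO_Y\otimes T_{v_0}\bbP^{p-1}$, on which $\mu_p$ acts with weights $1,\ldots,p-1$. The proof below is a form of equivariant localization; compare \cite{EG}.

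\begin{proposition}\label{prop:fixed}
Let $f\in\bbZ[\fS_N]$. If $f$ acts nilpotently on $M(X^N)$ modulo $p$, then it acts nilpotently on $M(Y^N)$ modulo $p$.
\end{proposition}
\begin{proof}
All Chow groups in this proof are taken modulo $p$. Replacing $f$ by a power, we may assume that it acts as zero on $M(X^N)$. Fix $j>N(p-1)$, and set
\[
U:=\bbA^j_{k_0}\setminus\{0\}\,,\qquad S:=U/\mu_p\,,\qquad\cW:=(P^N\times U)/\mu_p\,,
\]
where $\mu_p$ acts on $U$ by scalars. The scheme $S$ is the complement of the zero section in $\cO_{\bbP^{j-1}}(-p)$, so it is smooth. The morphism $\cW\to S$ is smooth and projective. Through the graphs of the permutations, $f$ defines a relative correspondence $f_S\in\CH^*(\cW\times_S\cW)$.

\medbreak\noindent\textbf{Step 1:} We show that $f_S$ is nilpotent. Let $u_1$ be the first coordinate on $U$. The generic fiber of $\cW\to S$ is the base change of $X^N$ along the embedding $k\to k_0(S)$ given by $b\mapsto u_1^p$. So $f_S$ vanishes on the generic fiber, and it is supported over a proper closed subset $S'\subset S$.

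The group $\mathrm{GL}_j(k_0)$ acts compatibly on $\cW$ and on $S$, and it fixes $f_S$. Thus $f_S$ is supported over every translate of $S'$. The action on $S(k_0)$ is transitive, so finitely many translates have empty intersection. The composition of relative correspondences supported over $S'$ and $S''$ is supported over $S'\cap S''$, by the refined intersection product \cite[\S8.1]{Fulton}. Hence $f_S^\nu=0$ for some $\nu$.

\medbreak\noindent\textbf{Step 2:} We restrict to the fixed locus. Let $t\in\CH^1(S)$ be the first Chern class of the line bundle attached to the standard character of $\mu_p$. Up to sign, it is the hyperplane class of $\bbP^{j-1}$. The description of $S$ gives
\begin{equation}\label{eq:BG}
\CH^*(Y^{2N}\times S)=\CH^*(Y^{2N})[t]/(t^j)\,.
\end{equation}
The normal bundle of $\cV:=Y^N\times S$ in $\cW$ has top Chern class
\[
\big((p-1)!\,t^{p-1}\big)^N=(-1)^Nt^{N(p-1)}\,.
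\]
The graph of a permutation of $\cW$ meets $\cV\times_S\cV$, scheme-theoretically, in the graph of the same permutation of $\cV$. The excess bundle is isomorphic to the above normal bundle. By the excess intersection formula \cite[Thm.~6.3]{Fulton}, the restriction of $f_S^\nu$ to $\cV\times_S\cV$ equals $(-1)^Nt^{N(p-1)}$ times the class of $f^\nu$ in $\CH^*(Y^{2N})$. Since $j>N(p-1)$, that class is zero by \eqref{eq:BG}.
\end{proof}

\section{A jump of Hodge numbers}
We return to the family \eqref{eq:Y}. Write $E_0$, $B_0$ and $Y_0$ for the special fibers of $\cE$, $\cB$ and $\cY$, and $\pi:Y_0\to B_0$ for the projection.

\begin{lemma}\label{lem:RDP}
The surface $Y_0$ has exactly $n^2$ singular points, and they are rational double points. \'Etale locally at each of them, $Y_0$ is given by
\begin{equation}\label{eq:local}
y^p=x_1^{m_1}+x_2^{m_2}\,.
\end{equation}
\end{lemma}
\begin{proof}
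The morphism $\sigma:B_0\to E_0$ is smooth away from the $n^2$ points whose two coordinates are ramification points. So $Y_0$ is smooth over $E_0^{(p)}$ away from their preimages. Since $E_0$ is supersingular, $V$ is purely inseparable of degree $p$, and each of these points has a single preimage.

Fix one of them. By translating a local parameter at the origin of $E_0$, we get local parameters $t_1$ and $t_2$ at the two branch points, and $t$ at their sum. Then $\sigma^*t=ut_1+t_2$ with $u$ a unit. Each $t_i$ is a unit times the $m_i$-th power of a local parameter on the $i$-th curve. Extracting $m_i$-th roots of units gives \'etale coordinates with $\sigma^*t=x_1^{m_1}+x_2^{m_2}$. Moreover $V^*t=y^p$ for a local parameter $y$ on $E_0^{(p)}$.

In Artin's list \cite{Artin2}, the singularity \eqref{eq:local} is $D_4^0$ for $p=2$, $E_6^0$ for $p=3$, and $A_{p-1}$ for $p\geq5$.
\end{proof}

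Let $Z\to Y_0$ be the minimal resolution. It is crepant, and $Z$ is a smooth projective surface over $\overline{\bbF}_p$. Artin's theorem on the simultaneous resolution of rational double points \cite{Artin1} applies to the flat family $\cY$. It gives a finite extension of discrete valuation rings $R\subset R'\subset k_0$ and a smooth proper algebraic space
\begin{equation}\label{eq:model}
\cZ\longrightarrow\Spec R'
\end{equation}
with geometric generic fiber $Y$ and special fiber $Z$.

\begin{proposition}\label{prop:forms}
We have $\dim H^0(Z,\Omega^1_Z)\geq c\,n^2$.
\end{proposition}
\begin{proof}
Let $U$ be the smooth locus of $Y_0$, and $\omega$ a nonzero invariant form on $E_0$. Where $\sigma$ is smooth, wedge product with $\sigma^*\omega$ identifies $\Omega^1_{B_0/E_0}$ with $\Omega^2_{B_0}$. Since $V^*\omega=0$, the map $\pi^*\Omega^1_{B_0}\to\Omega^1_U$ factors through a map
\begin{equation}\label{eq:Kollar}
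\pi^*\Omega^2_{B_0}|_U\simeq\pi^*\Omega^1_{B_0/E_0}|_U\longrightarrow\Omega^1_U\,.
\end{equation}
This map is injective, because it splits the projection of $\Omega^1_U$ onto the differentials relative to $E_0^{(p)}$. In the coordinates \eqref{eq:local}, it sends $dx_1\wedge dx_2$ to a unit multiple of
\[
\theta:=\frac{dx_2}{m_1x_1^{m_1-1}}=-\frac{dx_1}{m_2x_2^{m_2-1}}\,.
\]

The canonical bundle of the $i$-th curve is the pull-back of $\cL_i^{\otimes(m_i-1)}$. Its ramification divisor is cut out by a section of the pull-back of $\cL_i$. So the pull-back of $\cL_1\boxtimes\cL_2$ is a subsheaf of $\Omega^2_{B_0}$, generated at the critical points by $x_1^{m_1-2}x_2^{m_2-2}\,dx_1\wedge dx_2$.

The surface $Y_0$ dominates the abelian surface
\[
A:=(E_0\times E_0)\times_{E_0}E_0^{(p)}\simeq E_0\times E_0^{(p)}\,,
\]
and $A\to E_0\times E_0$ is an isogeny of degree $p$. By Riemann-Roch, the space $H$ of sections of the pull-back of $\cL_1\boxtimes\cL_2$ to $A$ has dimension $pn^2/(m_1m_2)$. Through \eqref{eq:Kollar}, the space $H$ embeds in $H^0(U,\Omega^1_U)$. Near a singular point, its elements have the form
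\[
\phi\cdot x_1^{m_1-2}x_2^{m_2-2}\,\theta
\]
with $\phi$ regular on $Y_0$. Such a form is regular on $Z$ as soon as it has no pole along the exceptional curves. Let $v$ be the valuation of one of these curves.

\medbreak\noindent\textbf{Case $p=2$:} We have $x_1x_2\theta=(x_2/x_1)\,dx_2=(x_1/x_2)\,dx_1$. One of the two ratios has nonnegative valuation. So all of $H$ extends to $Z$, and $\dim H=2n^2/9$.

\medbreak\noindent\textbf{Case $p=3$:} We have $x_2^2\theta=(x_2^2/2x_1)\,dx_2$. It suffices to show that $v(x_1)\leq2v(x_2)$. Otherwise \eqref{eq:local} gives $v(x_2)=3a$, $v(y)=4a$ and $v(x_1)\geq6a+1$ for some $a\geq1$. The dualizing sheaf of $Y_0$ is locally generated by
\[
\frac{dx_1\wedge dy}{x_2^3}=\frac{x_1y}{x_2^3}\cdot\frac{dx_1}{x_1}\wedge\frac{dy}{y}\,.
\]
A logarithmic form has at most a simple pole. So this generator vanishes along the curve to order at least $(6a+1)+4a-9a-1=a$. This contradicts crepancy. Hence all of $H$ extends to $Z$, and $\dim H=3n^2/8$.

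\medbreak\noindent\textbf{Case $p\geq5$:} Write $x_1^2+x_2^2=z_1z_2$ with $z_1$ and $z_2$ linear forms. Then $\theta$ is a constant multiple of $dz_1/z_1$, so it has at most a simple pole along $v$. Hence $\phi\theta$ is regular if $\phi$ vanishes at the singular point. Vanishing at all the singular points imposes at most $n^2$ conditions on $H$. This leaves a subspace of dimension at least $pn^2/4-n^2$.
\end{proof}

\begin{corollary}\label{cor:Hodge}
The space $W:=\bigoplus_{i,j}H^j(Z,\Omega^i_Z)$ has dimension at least the number $r$ of \eqref{eq:numbers}.
\end{corollary}
\begin{proof}
Grade $W$ by the parity of $i+j$. The difference $\dim W^{\mathrm{even}}-\dim W^{\mathrm{odd}}$ is the Euler number of $Z$. It is constant in the family \eqref{eq:model}. Since $Y\to B$ is \'etale of degree $p$, it equals $pe$. Proposition \ref{prop:forms} and Serre duality give $\dim W^{\mathrm{odd}}\geq2cn^2$. Using \eqref{eq:large}, we obtain
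\[
\dim W=pe+2\dim W^{\mathrm{odd}}\geq pe+4cn^2>pe+4p^2(g_1+g_2)=r-1\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:insep}}\label{sec:final}
Let $X$, $Y$, $l$, $r$ and $N$ be as in \S\ref{sec:examples}, and let $f\in\bbZ[\fS_N]$ be the element of Lemma \ref{lem:staircase}. We also write $f$ for its image in the integral endomorphism ring $\Lambda:=\End(M(X^N))$.

\medbreak\noindent\textbf{Step 1:} The correspondence $f_l$ is divisible by $p$. Indeed, $X_l\simeq P_l$, and $\rho(M(P))\leq r-1$ by Proposition \ref{prop:upper}. So the ideal generated by $a_r$ acts as zero on $M(X_l^N)$ modulo $p$.

\medbreak\noindent\textbf{Step 2:} The element $f$ is not nilpotent in $\Lambda/p$. Suppose that it is. By Proposition \ref{prop:fixed}, some power $f^\nu$ has class zero in $\CH^*(Y^{2N})/p$. After enlarging $R'$, this relation holds over the fraction field of $R'$.

Apply the specialization homomorphism of the smooth family $\cZ^{2N}\to\Spec R'$; see \cite[\S20.3]{Fulton}, and \cite{Stacks} for algebraic spaces. It takes the closure of a cycle and intersects it with the special fiber. So it sends the graph of a permutation of $Y^N$ to the graph of the same permutation of $Z^N$. Thus $f^\nu$ has class zero in $\CH^*(Z^{2N})/p$.

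Over a perfect field, Chow correspondences between smooth projective schemes act on Hodge cohomology, extending the action of morphisms; see Chatzistamatiou-R\"ulling \cite{CR}. In characteristic $p$, multiples of $p$ act as zero. By the K\"unneth formula, the Hodge cohomology of $Z^N$ is $W^{\otimes N}$, on which $\fS_N$ acts with the Koszul signs. Hence $f^\nu$ acts as zero on $W^{\otimes N}$. This contradicts Corollary \ref{cor:Hodge} and Lemma \ref{lem:staircase}.

\medbreak\noindent\textbf{Step 3:} We construct the idempotent. By Step 1 and Lemma \ref{lem:transfer}, there is an $h\in\Lambda$ with $h_l=0$ and $h\equiv f^2$ modulo $p$. Pushing forward from $l$ to $k$ gives $ph=0$.

The ring $\bbF_p[\fS_N]$ is finite, so $h^i-h^j\in p\Lambda$ for some $0<i<j$. Multiplying by $h$, we get $h^{i+1}=h^{j+1}$. The positive powers of $h$ therefore form a finite semigroup, and one of them is an idempotent $\varepsilon$. We have $\varepsilon_l=0$. By Step 2, $\varepsilon$ is nonzero modulo $p$. The summand $M$ of $M(X^N)$ cut out by $\varepsilon$ has the required properties. \qed

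\end{document}
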